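# Coxeter groups with planar boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finitely generated Coxeter group has a planar CAT(0) boundary if and only if all its CAT(0) boundaries are planar, if and only if it is virtually the fundamental group of a compact aspherical 3-manifold. We also give an equivalent finite criterion on the Coxeter matrix. This proves the conjecture of Dani, Haulmark and Walsh for all Coxeter groups.

## 1. Introduction

A space is *planar* if it embeds in $S^2$. A *CAT(0) boundary* of a group is the visual boundary of a proper CAT(0) space on which the group acts geometrically. Following questions of Schreve and Stark [SS], Dani, Haulmark and Walsh [DHW] made the following conjecture: if a CAT(0) group has one planar boundary, then all its boundaries are planar and it is virtually a compact 3-manifold group.

### Previous results

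To my knowledge, the best results for Coxeter groups are the following.

* A planar nerve yields a virtual 3-manifold group whose Davis complex has planar boundary [DO, Św]. The converse fails [DHW].
* For right-angled groups with triangle-free, non-planar defining graph, [DHW] proves that every boundary is non-planar unless an exceptional graph $\Pi$ appears in the defining graph of a finite-index subgroup. The exception disappears if the graph is inseparable and the boundary is locally connected without local cut points.
* Haïssinsky [Ha] proved the conjecture for cubulated hyperbolic groups, which include hyperbolic Coxeter groups.
* Danielski, Kapovich and Świątkowski [DKS], building on Bourdon and Kleiner [BK], characterized the hyperbolic Coxeter groups with Sierpiński carpet or Menger curve boundary. Some non-hyperbolic families with Menger boundary are treated in [HHS].

### New results

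Let $(W,S)$ be a Coxeter system with $S$ finite. Let $\Gamma$ be the graph on $S$ with an edge $st$ whenever $m_{st}<\infty$.

A set $U\subseteq S$ is *spherical* if $W_U=\langle U\rangle$ is finite. The *nerve* of $U$ is the simplicial complex of its nonempty spherical subsets. Let $U^\infty$ be the union of the non-spherical irreducible components of $U$. Thus $W_U$ is the product of $W_{U^\infty}$ and a finite group, and $U\subseteq V$ implies $U^\infty\subseteq V^\infty$. Call $U$ *elementary* if $|U^\infty|\le2$. This means that $W_U$ is finite or two-ended.

A *separator* of a graph is a vertex set, possibly empty, whose removal leaves at least two components. We write $N(P)$ for the set of vertices outside $P$ having a $\Gamma$-neighbour in $P$.

**Definition.**

* A set $R\subseteq S$ is a *part* if $N(P)$ is elementary for every component $P$ of $\Gamma-R$.
* The *torso* of a part $R$ is the subgraph of $\Gamma$ induced on $R^\infty$, together with a *virtual edge* $ab$ whenever $\{a,b\}=N(P)^\infty$ for some component $P$ of $\Gamma-R$.
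* A *block* is a non-elementary part whose torso has no elementary separator. It is *closed* if the nerve of $R^\infty$ is a 2-sphere.

**Theorem A.** *The following are equivalent.*

1. *Some CAT(0) boundary of $W$ is planar.*
2. *Every CAT(0) boundary of $W$ is planar.*
3. *$W$ is virtually the fundamental group of a compact aspherical 3-manifold, possibly with boundary.*
4. *Every block has a planar torso, and no block other than $S$ is closed.*

**Theorem B.** *$W$ is virtually the fundamental group of a compact 3-manifold if and only if every block has a planar torso.*

Call $\Gamma$ *inseparable* if it has no elementary separator. This agrees with the notions used in [DHW, DKS].

**Corollary C.** *Let $\partial X$ be any CAT(0) boundary of $W$.*

(a) *If $\Gamma$ is inseparable, then $\partial X$ is planar if and only if the graph induced on $S^\infty$ is planar, if and only if the nerve of $S^\infty$ is planar.*

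(b) *If $\partial X$ is a Sierpiński carpet, then $\Gamma$ is inseparable and the nerve of $S^\infty$ is planar.*

Part (a) removes four hypotheses from the second main theorem of [DHW]: right angles, triangle-freeness, local connectivity, and absence of local cut points. Part (b) confirms the suggestion in [Św, Remark 3] without assuming hyperbolicity.

**Example.** Subdivide every edge of the $K_{3,3}$ with sides $\{a,b,c\}$ and $\{x,y,z\}$, and add edges $xy$ and $yz$. With all labels 2, this is an instance of $\Pi$. The set $\{x,y,z\}$ is an elementary separator, and $\{a,x,y,z\}$ is a block with torso $K_4$. If we change $m_{xy}$ to 3, then $\{a,b,c,x,y,z\}$ becomes a block with non-planar torso, so every boundary is non-planar.

The main step is (1)⇒(4). We draw each torso in the boundary, using limit sets of elements with prescribed descents, so that independent edges are disjoint. Blocks are modelled on Tutte's 3-connected components and on the visual decompositions of [MT1].

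## 2. Preliminaries

We identify subsets of $W$ with induced subgraphs of the Cayley graph. Let $\ell$ be word length, and let $\alpha_s$ be the simple roots. For $w\in W$, $s\in S$ and $\sigma\subseteq S$, put
$$D(w)=\{s:\ell(sw)<\ell(w)\},\qquad H_s=\{w:s\notin D(w)\},\qquad E_\sigma=\{w:D(w)\subseteq\sigma\}.$$
We use the following standard facts [Da, Hu].

**(F1)** We have $\ell(ws)>\ell(w)$ if and only if $w\alpha_s$ is positive. The set $D(w)$ is spherical, hence a clique of $\Gamma$. If $w$ is a prefix of a reduced word for $w'$, then $D(w)\subseteq D(w')$. In particular $E_\sigma$ is closed under prefixes. Exactly one of $w,sw$ lies in $H_s$, and the edges leaving $H_s$ are exactly the edges of the form $\{w,sw\}$.

**(F2)** Given $R\subseteq S$, every $w$ is uniquely $uh$ with $u\in W_R$ and $h\in E_{S-R}$. Moreover $\ell(uh)=\ell(u)+\ell(h)$ and
$$D(uh)\subseteq D(u)\cup D(h).$$
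To see the inclusion, let $s\notin D(u)\cup D(h)$. Then $u^{-1}\alpha_s$ is a positive root supported on $R\cup\{s\}$, so $h^{-1}$ keeps it positive.

**(F3)** A proper special subgroup of an infinite irreducible Coxeter group has infinite index [De, Proposition 4.2]. So if $A=A^\infty$ and $x\in A$, then $E_{\{x\}}\cap W_A$ is infinite. By König's lemma it contains a geodesic ray from $1$.

Let $R\subseteq S$ and $w\notin W_R$, and write $w=uh$ as in (F2). The nonempty clique $D(h)$ lies in a single component $P$ of $\Gamma-R$. Call $(P,uW_{N(P)})$ the *label* of $w$.

**Lemma 2.1.** *The label is constant on each component of $W-W_R$.*

*Proof.* Suppose $w=uh$ and $ws$ both lie outside $W_R$.

If $hs\in E_{S-R}$, then $h$ and $hs$ are nontrivial and one is a prefix of the other. They share a descent, so the labels agree.

Otherwise $hs=xh$ for some $x\in R$, and this element is longer than $h$. The clique $D(hs)$ contains $D(h)\cup\{x\}$, so $x\in N(P)$. Hence $ws=(ux)h$ has the same label as $w$. ∎

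## 3. Limit sets

Let $W$ act geometrically on a proper CAT(0) space $X$, and fix $x_0\in X$. For $F\subseteq W$, let $\Lambda(F)$ be the set of accumulation points of $Fx_0$ in $\partial X$. Sets at finite Hausdorff distance have the same limit set. There is a constant $c$ such that every path from $wx_0$ to $w'x_0$ is *shadowed* by an edge path from $w$ to $w'$: the two $c$-fellow travel in $X$ after monotone reparametrization.

**Lemma 3.1.** $\bigcap_{s\in S}\Lambda(H_s)=\emptyset$.

*Proof.* We first show that for $w\in H_s$ the segment $[x_0,wx_0]$ stays uniformly close to $H_sx_0$ (compare [MT2]). Shadow it by an edge path, and let $g\notin H_s$ be a vertex of that path. The path crosses an edge of the form $\{u,su\}$ both before and after $g$. The convex function $x\mapsto d(x,sx)$ is uniformly bounded at the corresponding two points of the segment, hence between them. So $gx_0$ is uniformly close to $sgx_0\in H_sx_0$.

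Now suppose $\xi\in\bigcap_s\Lambda(H_s)$. The ray $[x_0,\xi)$ then stays close to every $H_sx_0$. So there are infinitely many $g_n\in W$ within a fixed distance of every $H_s$.

In the Davis complex, with Moussong's CAT(0) metric, the closed half-spaces corresponding to the $H_s$ are convex, and their intersection is the compact fundamental chamber. The segments $[1,g_n]$ subconverge to a ray. By convexity of the distance to a convex set, this ray lies in all the half-spaces. This is a contradiction. ∎

**Lemma 3.2.** *Every $\xi\in\partial X-\Lambda(F)$ has a neighbourhood $V$ in $X\cup\partial X$ such that all $w$ with $wx_0\in V$ lie in one component of $W-F$.*

*Proof.* Let $V_t$ be the set of $y\in X\cup\partial X$ such that $[x_0,y]$ meets the open unit ball about the point at distance $t$ along $[x_0,\xi)$. These sets form a neighbourhood basis at $\xi$, and each $V_t\cap X$ is path connected. For large $t$, the set $V_t$ misses the closed $c$-neighbourhood of $Fx_0$. Paths in $V_t\cap X$ are then shadowed by edge paths avoiding $F$. ∎

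**Lemma 3.3.** *If $\Gamma$ has an elementary separator $U$, then removing some set of at most two points from $\partial X$ leaves a disconnected space.*

*Proof.* Since $W_U$ is virtually cyclic, $|\Lambda(W_U)|\le2$. By Lemmas 2.1 and 3.2, labels define a locally constant function on $\partial X-\Lambda(W_U)$.

Take $s,t$ in different components of $\Gamma-U$. The ray $stst\cdots$ lies in $H_x$ for every $x\ne s$, while $W_U\subseteq H_s$. By Lemma 3.1 its limit point is outside $\Lambda(W_U)$. The same holds for $tsts\cdots$, and the two limit points have different labels. ∎

From now on a *ray* is a proper infinite edge path in $W$. Two rays in $F\subseteq W$ are *equivalent in $F$* if, for every finite $K\subset W$, they have tails in the same component of $F-K$.

**Lemma 3.4.** *If $r,r'$ are equivalent in $F$, then some continuum in $\Lambda(F)$ contains $\Lambda(r)\cup\Lambda(r')$.*

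*Proof.* Let $C_n$ be the component of $F-\{\ell\le n\}$ containing tails of both rays. Map it to $X$ by the orbit map, sending edges to geodesics. The closures of the images in $X\cup\partial X$ are nested continua. Take their intersection. ∎

## 4. An obstruction to planarity

Throughout Sections 4–6, fix a block $R$ with torso $T$, and put $J=R^\infty$. For $\sigma\subseteq J$ let
$$F_\sigma=E_\sigma\cap W_J .$$
A *$\sigma$-ray* is a geodesic ray in $F_\sigma$ starting at $1$.

A *virtual line* is a coset $\lambda=g\langle a,b\rangle$ with $g\in W_J$ and $ab$ a virtual edge. It is a line in the Cayley graph. For $F\subseteq W_J$ define
$$\widehat F=F\cup\bigcup\lambda E_P .$$
The union is over all virtual lines $\lambda=g\langle a,b\rangle\subseteq F$ and all components $P$ of $\Gamma-R$ with $N(P)^\infty=\{a,b\}$. This operation preserves inclusions and commutes with left translation by $W_J$.

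**Lemma 4.1.** *The two halves of a virtual line $\lambda$ are equivalent in $\widehat\lambda$.*

*Proof.* We may assume $\lambda=\langle a,b\rangle$. Choose $P$ with $N(P)^\infty=\{a,b\}$, and put $\tau=N(P)-\{a,b\}$.

As $J$ is not elementary, there is a vertex $z\in J-N(P)$. The graphs $T-(\tau\cup\{b\})$ and $T-(\tau\cup\{a\})$ are connected. So there is a path in $T$ from $a$ through $z$ to $b$ that avoids $\tau$ and the edge $ab$. Replace its virtual edges by paths through the corresponding components of $\Gamma-R$. This gives an $a$–$b$ path in $\Gamma-(P\cup\tau)$. A shortest such path, together with a shortest $a$–$b$ path with interior in $P$, forms an induced cycle $C$ of length at least four.

The Davis complex of $W_C$ is a plane. Its 1-skeleton is the Cayley graph of $W_C$, and the edges at each vertex have the cyclic order of $C$. The line $\lambda$ cuts it into two half-planes. Each of $a,b$ reverses the orientations of both $\lambda$ and the plane, so it preserves each half-plane. Hence, for one closed half-plane $\Omega$, the edges leaving $\lambda$ into $\Omega$ are exactly those labelled by $C\cap P$.

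Write a vertex of $\Omega$ as $uh$, with $u\in\langle a,b\rangle$ and $a,b\notin D(h)$. Every geodesic from $u$ to $uh$ meets $\lambda$ only at $u$, so $D(h)\subseteq P$. Thus the vertices of $\Omega$ lie in $\lambda E_P$. A half-plane has one end, and the lemma follows. ∎

**Lemma 4.2.** *If $\sigma,\sigma'\subseteq J$ are disjoint, then $\Lambda(\widehat F_\sigma)\cap\Lambda(\widehat F_{\sigma'})=\emptyset$.*

*Proof.* By (F2), $\widehat F_\sigma\subseteq H_s$ for $s\in R-\sigma$, and likewise for $\sigma'$. So a common limit point $\xi$ lies in $\Lambda(H_s)$ for every $s\in R$. Since $W_R\subseteq H_s$ for $s\notin R$, Lemma 3.1 gives $\xi\notin\Lambda(W_R)$.

By Lemmas 3.2 and 2.1, some elements of $\widehat F_\sigma-W_R$ and $\widehat F_{\sigma'}-W_R$ have the same label $(P,uW_{N(P)})$. So $uW_{N(P)}$ contains a virtual line lying in $F_\sigma$ and one lying in $F_{\sigma'}$. Both are cosets of the finite-index subgroup $W_{N(P)^\infty}$ of $W_{N(P)}$, so they have the same nonempty limit set. That set lies in $\Lambda(H_s)$ for all $s\in S$, contradicting Lemma 3.1. ∎

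**Proposition 4.3.** *Suppose $\partial X$ is planar. Let $\Delta$ be a finite simple graph. Assign to its vertices $k$ pairwise disjoint sets $\sigma_k\subseteq J$ and $\sigma_k$-rays $r_k$. Suppose that $r_k$ and $r_l$ are equivalent in $\widehat F_{\sigma_k\cup\sigma_l}$ for every edge $kl$. Then $\Delta$ is planar.*

*Proof.* Embed $\partial X$ in $S^2$ and pick $p_k\in\Lambda(r_k)$. For each edge $kl$, Lemma 3.4 gives a continuum in $\Lambda(\widehat F_{\sigma_k\cup\sigma_l})$ containing $p_k$ and $p_l$. By Lemma 4.2, edges with no common endpoint receive disjoint continua.

Thicken the continua to connected open subsets of $S^2$ with the same disjointness property. Perturb the $p_k$ to be distinct, and draw each edge in its open set, in general position. Independent edges do not cross in this drawing. By the Hanani–Tutte theorem [Tu], a graph with a drawing in which every two independent edges cross an even number of times is planar. ∎

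## 5. The ends of $F_\sigma$

Connectivity and adjacency of subsets of $J$ now refer to $T$. We write $N_T(B)$ for the set of neighbours of $B$ outside $B$. For $A\subseteq J$, put
$$A^\perp=\{s\in J-A: m_{sx}=2\text{ for all }x\in A\}.$$

Fix a nonempty $\sigma\subseteq J$. Let $\varphi$ be the linear functional with $\varphi(\alpha_s)=1$ for $s\in\sigma$ and $\varphi(\alpha_s)=0$ otherwise. For $w\in F_\sigma$, partition $J$ into $J_+(w)$, $J_0(w)$ and $J_-(w)$ according to the sign of $\varphi(w\alpha_s)$. A path *ascends* if $\ell$ increases along it.

**Lemma 5.1.** *Let $w\in F_\sigma$ and $s,t\in J$ be distinct.*

(a) *$s\in J_-(w)$ if and only if $ws$ is shorter than $w$. Also $s\in J_0(w)$ if and only if $ws=xw$ for some $x\in J-\sigma$. Finally, $s\in J_+(w)$ if and only if $ws$ is longer than $w$ and lies in $F_\sigma$.*

(b) *Let $s\in J_+(w)$. The alternating path $w,ws,wst,\dots$ ascends in $F_\sigma$ for $m_{st}$ steps if $t\in J_+(w)$, and for $m_{st}-1$ steps if $t\in J_0(w)$. Here $m_{st}=\infty$ is allowed.*

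(c) *The set $A=(J-J_+(w))^\infty$ lies in $J_0(w)$, and $w\in W_{A^\perp}$.*

(d) *$J_+(w)\neq\emptyset$. Hence every ascending path in $F_\sigma$ lies on a $\sigma$-ray.*

*Proof.* (a) If $\varphi(w\alpha_s)=0$, then $\alpha_s=\pm\sum_{x\in J-\sigma}c_xw^{-1}\alpha_x$ with $c_x\ge0$. The roots $w^{-1}\alpha_x$ are positive and $\alpha_s$ is simple. So $w\alpha_s=\alpha_x$ for some $x\in J-\sigma$, and $ws=xw$. Conversely, $ws=xw$ gives $w\alpha_s=\pm\alpha_x$. The remaining statements follow from (F1).

(b) If $wu$ is a vertex of the path and $y$ is the next letter, then $u\alpha_y$ is a nonnegative combination of $\alpha_s$ and $\alpha_t$. For the first $m_{st}-1$ steps its $\alpha_s$-coefficient is positive. So $\varphi(wu\alpha_y)>0$ in the stated ranges, and (a) applies inductively.

(c) Put $U=J_0(w)\cup J_-(w)$. If a positive root $\beta$ of $W_U$ has support meeting $J_-(w)$, then $\varphi(w\beta)<0$. So there are at most $\ell(w)$ such roots. If $u\in W_U$ has no descent in $J_0(w)$, then every positive root made negative by $u^{-1}$ is of this kind, so $\ell(u)\le\ell(w)$. Therefore $W_{J_0(w)}$ has finite index in $W_U$. By (F3), $A\subseteq J_0(w)$.

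For the second assertion, induct on $\ell(w)$. If $w\ne1$, choose $s\in J_-(w)$. Then $s\in U-U^\infty\subseteq A^\perp$, so $A\subseteq J_0(ws)$. Hence $A\subseteq(J-J_+(ws))^\infty$. By induction $ws\in W_{A^\perp}$, and so $w\in W_{A^\perp}$.

(d) We have $J_+(1)=\sigma$. If $w\ne1$, then $J_-(w)\ne\emptyset$, so $U\ne U^\infty$ by (c). Since $J=J^\infty$, we get $U\neq J$. ∎

A $\sigma$-ray $r$ *touches* $x\in J-\sigma$ if $r$ and $xr$ are equivalent in $\widehat{F_\sigma\cup xF_\sigma}$. This depends only on the equivalence class of $r$ in $\widehat F_\sigma$. It holds whenever $xg$ is adjacent to $g$ for infinitely many vertices $g$ of $r$.

Say that $\sigma$ *sees* $A\subseteq J-\sigma$ if a single $\sigma$-ray touches every element of $A$. In particular, $\sigma$ sees $A$ if there is a $\sigma$-ray in $W_{A^\perp}$.

Call $w\in F_\sigma-\{1\}$ *regular* if $J_+(w)$ is connected and every vertex of $J_0(w)$ has a neighbour in $J_+(w)$. Otherwise call it *irregular*.

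**Lemma 5.2.** *Let $w\in F_\sigma$, and suppose all longer elements of $F_\sigma$ are regular. Let $B\subseteq J_+(w)$ be nonempty and connected. Then all $\sigma$-rays meeting $wB$ are equivalent in $\widehat F_\sigma$. They touch every $x\in N_T(B)-\sigma$ that commutes with $w$.*

*Proof.* Fix a finite set $K$. For a $\sigma$-ray $r$, let $\kappa(r)$ be the component of $\widehat F_\sigma-K$ containing a tail of $r$. Call $g\in F_\sigma$ *good* if $\kappa$ is constant on the $\sigma$-rays through $g$, and then write $\kappa(g)$ for its value. All sufficiently long elements are good.

Suppose $s,t\in J_+(g)$ are adjacent and $gs,gt$ are good. We claim $\kappa(gs)=\kappa(gt)$. Consider the two alternating paths from $g$ given by Lemma 5.1(b). If $m_{st}<\infty$, they end at the same vertex and extend to $\sigma$-rays with a common tail. If $st$ is virtual, they form a virtual line in $F_\sigma$, and Lemma 4.1 applies. This proves the claim.

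By regularity and downward induction on length, every element of $F_\sigma$ longer than $w$ is good. The claim at $g=w$ shows that $\kappa$ is constant on $wB$. Since $K$ was arbitrary, the first assertion follows.

For the second, it suffices to construct one $\sigma$-ray that meets $wB$ and touches $x$. Consider triples $(g,y,b)$ with $g\in F_\sigma$, $y\in J$, $xg=gy$, and $b\in J_+(g)$ adjacent to $y$. Then $y\in J_0(g)$. Start with $(w,x,b)$, where $b\in B$, and follow the ascending path $g,gb,gby,\dots$ of Lemma 5.1(b).

If $by$ is virtual, this path is infinite. Together with its $x$-translate it forms the virtual line $g\langle b,y\rangle$, and we are done by Lemma 4.1.

Otherwise stop after $m_{by}-1$ steps, at $g'$. The braid relation gives $xg'=g'y'$ with $y'\in\{b,y\}$. As $g'$ is regular, $y'$ has a neighbour $b'\in J_+(g')$. Continue with $(g',y',b')$. If this goes on forever, the resulting ray has infinitely many vertices adjacent to their $x$-translates, so it touches $x$. ∎

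A *cone separator* is a separator $U$ of $T$ with $U\ne U^\infty$. Put
$$\mathcal A=\{U^\infty: U\text{ is a cone separator}\}.$$
Since $T$ has no elementary separator, every $A\in\mathcal A$ has at least three elements.

**Proposition 5.3.** *If $\sigma\subseteq J$ is nonempty and connected, then at least one of the following holds.*

(i) *All $\sigma$-rays are equivalent in $\widehat F_\sigma$, and $\sigma$ sees $N_T(\sigma)$.*

(ii) *$\sigma$ sees some $A\in\mathcal A$ with $\sigma\cap A^\perp\ne\emptyset$.*

*Proof.* If there are no irregular elements, Lemma 5.2 with $w=1$ and $B=\sigma$ gives (i).

For each irregular $w$, choose a component $B_w$ of $J_+(w)$, and put
$$U_w=N_T(B_w)\cup J_-(w)\subseteq J-J_+(w),\qquad A_w=U_w^\infty.$$
The set $B_w$ is a component of $T-U_w$, and irregularity says that $J\ne B_w\cup U_w$. So $U_w$ is a separator.

By Lemma 5.1(c), $A_w\subseteq J_0(w)$ and $w\in W_{A_w^\perp}$. Since $J_-(w)\neq\emptyset$, it follows that $A_w\in\mathcal A$. Also $A_w\subseteq N_T(B_w)$. For $x\in A_w$ we have $\varphi(\alpha_x)=\varphi(w\alpha_x)=0$, so $A_w\cap\sigma=\emptyset$. Finally, $\emptyset\ne D(w)\subseteq\sigma\cap A_w^\perp$.

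If there are finitely many irregular elements, take a longest one, $w$. By Lemma 5.2, $\sigma$ sees $A_w$.

Otherwise some $A$ equals $A_w$ for infinitely many $w$. Then $F_\sigma\cap W_{A^\perp}$ is infinite and closed under prefixes, so it contains a $\sigma$-ray. Hence $\sigma$ sees $A$. ∎

## 6. Proof of (1)⇒(4)

Assume that $\partial X$ is planar.

**Lemma 6.1.** *No $A\in\mathcal A$ is seen by three pairwise disjoint sets.*

*Proof.* Suppose $\sigma_1,\sigma_2,\sigma_3$ are disjoint and see $A$, by means of rays $r_1,r_2,r_3$. Choose distinct $x_1,x_2,x_3\in A$. By (F3) there is an $\{x_j\}$-ray $q_j$ in $W_A$.

Fix $i,j$, and put $F=F_{\sigma_i\cup\{x_j\}}$. By (F2), $uF_{\sigma_i}\subseteq F$ for every vertex $u$ of $q_j$. If $u,ux$ are consecutive vertices of $q_j$, then $r_i$ touches $x$, so $ur_i$ and $uxr_i$ are equivalent in $\widehat F$. Thus every $ur_i$ is equivalent to $r_i$ in $\widehat F$.

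The ray $ur_i$ starts at $u\in q_j$, and by (F2) all its vertices have length at least $\ell(u)$. Letting $\ell(u)\to\infty$ shows that $r_i$ and $q_j$ are equivalent in $\widehat F$. Proposition 4.3 now says that $K_{3,3}$ is planar, a contradiction. ∎

**Proposition 6.2.** $\mathcal A=\emptyset$.

*Proof.* Suppose not. We begin with two observations about an inclusion-minimal $A\in\mathcal A$.

(α) *A connected set $\sigma$ with $N_T(\sigma)^\infty=A$ sees $A$.* This is clear in case (i) of Proposition 5.3. In case (ii), $\sigma$ sees some $A'\in\mathcal A$ contained in $N_T(\sigma)$. Then $A'\subseteq A$, so $A'=A$.

(β) *If $U$ is a cone separator with $U^\infty=A$, then every component $B$ of $T-U$ sees $A$.* Indeed, $N_T(B)\cup(U-A)$ is a cone separator contained in $U$. Minimality forces $A\subseteq N_T(B)\subseteq U$, and (α) applies.

The set $\bigcup_{A\in\mathcal A}A^\perp$ is nonempty, since it contains $U-U^\infty$ for every cone separator $U$. Choose $v$ in this set with largest possible degree in $T$. In either case of Proposition 5.3, $\{v\}$ sees some $A\in\mathcal A$ with $v\in A^\perp$. Both properties pass to subsets of $A$, so we may take $A$ minimal in $\mathcal A$.

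Let $U=A\sqcup\tau$ be a cone separator with $U^\infty=A$. Thus $\tau\subseteq A^\perp$ is nonempty and spherical. By (β) and Lemma 6.1, $T-U$ has exactly two components $B,B'$, and

$$\text{no single vertex of }U\text{ sees }A. \tag{$*$}$$

In particular $v\notin U$, say $v\in B'$. There are three cases.

*Case 1: $\tau\cup\{v\}$ is not spherical.* The set $I=(\tau\cup\{v\})^\infty$ contains some $v'\in\tau$. By (F3) there is a $\{v'\}$-ray in $W_I\subseteq W_{A^\perp}$. So $\{v'\}$ sees $A$, contradicting $(*)$.

*Case 2: $\tau\cup\{v\}$ is spherical and $B'\ne\{v\}$.* Then $U\cup\{v\}$ is a cone separator with $(U\cup\{v\})^\infty=A$. By (β), two components of its complement see $A$. So does $\{v\}$, contradicting Lemma 6.1.

*Case 3: $\tau\cup\{v\}$ is spherical and $B'=\{v\}$.* Then $\deg v\le|U|$. Any $v'\in\tau$ is adjacent to all $|U|$ vertices of $(U\cup\{v\})-\{v'\}$. By the choice of $v$, it has no other neighbours. Hence $N_T(\{v'\})^\infty=A$, and (α) contradicts $(*)$. ∎

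So Proposition 5.3(i) holds for every nonempty connected $\sigma$, and in particular for every edge of $T$. Choose an $\{s\}$-ray for each $s\in J$, and apply Proposition 4.3 with $\Delta=T$. This shows that **$T$ is planar**.

Finally, suppose $R$ is closed. The Davis complex of $W_J$ is then a contractible 3-manifold without boundary. So a torsion-free finite-index subgroup $G\le W$ has finite cohomological dimension $n\ge3$. By [Be, Proposition 1.5],
$$\check H^{n-1}(\partial X)\cong H^n(G;\mathbb ZG)\ne0 .$$
By Alexander duality, the only compact subset of $S^2$ with nonzero Čech cohomology in a degree at least 2 is $S^2$ itself. So $\partial X\cong S^2$, and $\Gamma$ is inseparable by Lemma 3.3. If $P$ were a component of $\Gamma-R$, the elementary set $N(P)$ would separate $P$ from the nonempty set $R-N(P)$. Hence $R=S$. This proves (1)⇒(4). ∎

## 7. Proof of (4)⇒(3)

We pass to a finite-index subgroup and glue manifolds along annuli, in the spirit of [KK, Ha, HST]. A congruence subgroup makes all the annuli match at once.

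The ring $\mathcal O=\mathbb Z[2\cos(\pi/m_{st}):s,t\in S]$ is a free abelian group of finite rank, and $W$ acts faithfully on $V=\bigoplus_s\mathcal O\alpha_s$. Let $G$ consist of the elements of even length that act trivially on $V/3V$. It is a normal subgroup of finite index. By Minkowski's lemma, a finite-order automorphism of $V$ that is trivial on $V/3V$ is the identity. In particular $G$ is torsion-free.

Put $G_U=G\cap W_U$. We claim that
$$G_U=G_{U^\infty}.\tag{7.1}$$
Suppose $uv\in G$, with $u\in W_{U^\infty}$ and $v\in W_{U-U^\infty}$. Then $u-1\equiv v^{-1}-1\pmod 3$. The images of these two maps lie in summands of $V$ spanned by disjoint sets of simple roots. So both maps vanish modulo 3. Since $v$ has finite order, $v=1$, which proves (7.1).

A *model* for a part $R$ consists of:

* a compact orientable aspherical 3-manifold $M$ with $\pi_1M=G_R$;
* finitely many disjoint simple closed curves in $\partial M$ such that, for every virtual edge $ab$ of $R$ and every $g\in W_R$, one of the curves represents a generator of $gG_{\{a,b\}}g^{-1}$ up to conjugacy in $G_R$.

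Assuming (4), we prove by induction on $|R|$ that every part has a model, with $\partial M\ne\emptyset$ unless $R$ is a closed block. Since $S$ is a part, this gives (3).

### Case 1: $R$ is elementary

By (7.1), $G_R$ is trivial or equals $G_{\{a,b\}}\cong\mathbb Z$, where $\{a,b\}=R^\infty$. Take a ball, or a solid torus with a longitude.

### Case 2: $R$ is a block

Put $J=R^\infty$, and embed the torso $T$ piecewise linearly in $S^2$. A spherical triple does not separate $T$, so its triangle bounds a face. There is no spherical 4-element set. Such a set would span a $K_4$, the non-spherical set $J$ would have a fifth vertex, and one of the four triangles would separate $T$.

Thus the embedding extends to the nerve $L$ of $J$, with the virtual edges meeting $L$ only in their endpoints. Triangulate $S^2$ so that $L$ is a full subcomplex and the virtual edges are edge paths.

Let $Q$ be a 3-ball bounded by this sphere. For $s\in J$, let $Q_s\subset\partial Q$ be the closed star of $s$ in the barycentric subdivision. For nonempty $\sigma\subseteq J$, the set $\bigcap_{s\in\sigma}Q_s$ is a $(3-|\sigma|)$-cell if $\sigma$ is spherical, and is empty otherwise. Davis's reflection construction [Da, Chapters 8–10], with mirrors $Q_s$, therefore gives a contractible 3-manifold
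$$\mathcal U=(W_J\times Q)/\!\sim$$
on which $W_J$ acts properly and cocompactly. The generators reverse orientation, and $\partial\mathcal U$ is nonempty unless $L=S^2$. Put $M=G_J\backslash\mathcal U$. By (7.1), $\pi_1M=G_R$.

Removing the interiors of the mirrors from a virtual edge $ab$ leaves an arc $\gamma_{ab}$ from $Q_a$ to $Q_b$. These arcs are disjoint, and $\gamma_{ab}$ meets no other mirror. Their $W_J$-translates form a properly embedded invariant 1-manifold in $\partial\mathcal U$. Its components are the lines $g\langle a,b\rangle\gamma_{ab}$, with stabilizers $g\langle a,b\rangle g^{-1}$. Its image in $M$ is the required family of curves, since $W_{R-J}$ centralizes $W_J$.

### Case 3: $R$ is neither elementary nor a block

Put $J=R^\infty$, and let $U$ be a minimal elementary separator of the torso $T$. By minimality, each vertex of $U$ has a neighbour in every component of $T-U$. Write $J-U=B_1\sqcup B_2$, where each $B_i$ is a nonempty union of components. Put $U'=U\cup(R-J)$ and $R_i=B_i\cup U'$. Then $(U')^\infty=U^\infty$ and
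$$W_R=W_{R_1}*_{W_{U'}}W_{R_2}.$$

Call the components of $\Gamma-R$ *old*. For old $P$, the set $N(P)\cap J$ is a clique of $T$, so $P$ is not adjacent to both $B_1$ and $B_2$. We need three facts.

* *Each $R_i$ is a part.* A component of $\Gamma-R_1$ is either old, or a union of vertices of $B_2$ and old components adjacent to $B_2$. In the second case its neighbours lie in the elementary set $U'$. The argument for $R_2$ is the same.
* *Every virtual edge of $R$ is a virtual edge of $R_1$ or $R_2$.* Each old component remains a component of $\Gamma-R_1$ or of $\Gamma-R_2$.
* *If $U^\infty=\{a,b\}$, then $ab$ is a virtual edge of both $R_i$.* Take a component of $T-U$ inside $B_2$. Together with the old components adjacent to it, it lies in a single component $P'$ of $\Gamma-R_1$. We have $\{a,b\}\subseteq N(P')\subseteq U'$, so $N(P')^\infty=\{a,b\}$. The argument for $R_2$ is the same.

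By induction $R_i$ has a model $M_i$. Since $R_i\neq S$, condition (4) gives $\partial M_i\ne\emptyset$.

The action of $G_R$ on the Bass–Serre tree expresses $G_R$ as the fundamental group of a finite graph of groups. For each orbit of vertices, choose a representative $gW_{R_i}$ and take a copy of $M_i$. Identify its fundamental group with the stabilizer $gG_{R_i}g^{-1}$ by conjugation. By (7.1), the incident edge groups correspond to subgroups $g'G_{U^\infty}g'^{-1}$ of $G_{R_i}$, with $g'\in W_{R_i}$.

If $U^\infty=\emptyset$, the edge groups are trivial. Join the copies by 1-handles, one for each edge, attached away from the curves and compatibly with orientations.

If $U^\infty=\{a,b\}$, every edge group is represented at each end by a curve of the model. Give each end of each edge its own parallel copy of that curve. For each edge, join annular neighbourhoods of the two copies by $(\text{annulus})\times[0,1]$, matching the oriented cores as the graph of groups prescribes. This can be done compatibly with orientations, because an annulus has an orientation-reversing homeomorphism fixing its core.

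In both cases the result $M$ is a compact orientable 3-manifold with nonempty boundary. It is a graph of aspherical spaces with $\pi_1$-injective edge spaces, realizing the graph of groups. So it is aspherical and $\pi_1M=G_R$.

The original curves in all the copies remain disjoint in $\partial M$. A virtual edge of $R$ is a virtual edge of some $R_i$, and every element of $W_R$ lies in $G_R\,gW_{R_i}$ for one of the chosen representatives $gW_{R_i}$. So these curves represent all the required subgroups. ∎

## 8. Proof of (3)⇒(2)

Bestvina, Kapovich and Kleiner [BKK] exclude non-planar graphs from such boundaries, but this alone does not give planarity [SS]. We instead adapt the argument of [BM, Be] for closed manifolds.

Let $\pi_1M$ have finite index in $W$, with $M$ a compact aspherical 3-manifold. Let $W$ act geometrically on a proper CAT(0) space $X$.

We use the boundary swapping theorem ([Be]; [GM, Theorem 1.3]). It says that if a group acts geometrically on two proper metric absolute retracts, then the boundary of a $\mathcal Z$-structure on one can be attached to the other to give a $\mathcal Z$-structure. The visual compactification of $X$ is a $\mathcal Z$-structure. So there is a compact metrizable absolute retract
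$$Y=\widetilde M\cup\partial X$$
in which $\partial X$ is a $\mathcal Z$-set. The space $Y$ is finite-dimensional because $\partial X$ is [Swe].

Put $Y_0=\operatorname{int}\widetilde M$ and $Z=Y-Y_0=\partial\widetilde M\cup\partial X$. For every open $O\subseteq Y$, the inclusions
$$O\cap Y_0\subseteq O\cap\widetilde M\subseteq O\tag{8.1}$$
are homotopy equivalences. We show that $Z\cong S^2$.

First, $Z$ is a homology 2-manifold over $k=\mathbb Z/2$. This is a case of Mitchell's theorem [Mi], and here is a direct verification using Verdier duality [Iv]. Let $j:Y_0\to Y$ and $i:Z\to Y$ be the inclusions, and let $\omega$ denote dualizing complexes. There is an exact triangle
$$i_*\omega_Z\to\omega_Y\to Rj_*\omega_{Y_0}\to .$$
For $z\in Z$, applying (8.1) to $Y$ and $Y-\{z\}$ gives $H_*(Y,Y-\{z\};k)=0$. Hence $i^*\omega_Y=0$. Also $\omega_{Y_0}=k_{Y_0}[3]$, and (8.1) gives $Rj_*k_{Y_0}=k_Y$. Restricting the triangle to $Z$ yields $\omega_Z\cong k_Z[2]$. So the local homology sheaf of $Z$ is constant of rank one and concentrated in degree 2, as required.

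A second countable homology 2-manifold is a surface (Wilder; see [Br, Theorem V.16.32]). So $Z$ is a closed surface. Since $Y$ and $Y_0$ are contractible, its reduced cohomology is
$$\widetilde H^p(Z;k)\cong H^{p+1}_c(Y_0;k)\cong H_{2-p}(Y_0;k),$$
which is that of $S^2$. Hence $Z\cong S^2$, and $\partial X\subseteq Z$ is planar.

Finally, (2)⇒(1) holds because $W$ acts geometrically on its CAT(0) Davis complex. This completes the proof of Theorem A. ∎

## 9. The remaining statements

**Proof of Theorem B.** Suppose every block has a planar torso. Run the induction of Section 7 without requiring asphericity, removing an open ball from each closed manifold that occurs. It produces a compact 3-manifold with fundamental group $G$.

Conversely, suppose $W$ is virtually a compact 3-manifold group. Let $R$ be a block with torso $T$, and put $J=R^\infty$. For each virtual edge $ab$, choose one corresponding component $P$ and a shortest $a$–$b$ path with interior in $P$. Let $S'$ be the union of $J$ and these paths, and let $\Gamma'$ be the induced graph. Then $J$ is a block of $(W_{S'},S')$ with the same torso $T$.

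We claim that no spherical set $U$ separates $\Gamma'$. The clique $U$ meets each chosen path in at most two consecutive vertices. So every vertex of $\Gamma'-U$ can be joined to $J-U$ in $\Gamma'-U$. The graph $T-U$ is connected, so it remains to join the endpoints of each of its edges in $\Gamma'-U$.

This is immediate unless the edge is a virtual edge $ab$ whose chosen path meets $U$ in its interior. There is at most one such edge, and in that case $U\cap J\subseteq N(P)-\{a,b\}$. The proof of Lemma 4.1 gives an $a$–$b$ path in $T$ avoiding both this set and the edge $ab$. This proves the claim.

So $W_{S'}$ is one-ended [Da, Theorem 8.7.2]. By Scott's core theorem, a torsion-free finite-index subgroup of $W_{S'}$ is the fundamental group of a compact orientable 3-manifold. By one-endedness, the prime decomposition and the sphere theorem, this manifold can be taken aspherical. Theorem A, applied to $W_{S'}$, shows that $T$ is planar. ∎

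**Proof of Corollary C.** (a) If $S$ is elementary, all three conditions hold. Otherwise $S$ is a block, because an elementary separator $U$ of its torso would give the elementary separator $U\cup(S-S^\infty)$ of $\Gamma$. It is the only block, by the argument at the end of Section 6. Its torso is the graph induced on $S^\infty$, so Theorem A gives the first equivalence. Case 2 of Section 7 shows that planarity of this graph implies planarity of the nerve, and the converse is clear.

(b) The carpet stays connected after removing at most two points. Apply Lemma 3.3 and part (a). ∎

## References

[Be] M. Bestvina, *Local homology properties of boundaries of groups*, Michigan Math. J. 43 (1996).

[BKK] M. Bestvina, M. Kapovich, B. Kleiner, *Van Kampen's embedding obstruction for discrete groups*, Invent. Math. 150 (2002).

[BM] M. Bestvina, G. Mess, *The boundary of negatively curved groups*, J. Amer. Math. Soc. 4 (1991).

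[BK] M. Bourdon, B. Kleiner, *Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups*, Groups Geom. Dyn. 7 (2013).

[Br] G. Bredon, *Sheaf Theory*, 2nd ed., Springer, 1997.

[DHW] P. Dani, M. Haulmark, G. Walsh, *Right-angled Coxeter groups with non-planar boundary*, Groups Geom. Dyn. 17 (2023), 127–155.

[DKS] D. Danielski, M. Kapovich, J. Świątkowski, *Complete characterizations of hyperbolic Coxeter groups with Sierpiński curve boundary and with Menger curve boundary*, arXiv:2110.01922.

[Da] M. Davis, *The Geometry and Topology of Coxeter Groups*, Princeton Univ. Press, 2008.

[DO] M. Davis, B. Okun, *Vanishing theorems and conjectures for the $\ell^2$-homology of right-angled Coxeter groups*, Geom. Topol. 5 (2001).

[De] V. Deodhar, *On the root system of a Coxeter group*, Comm. Algebra 10 (1982).

[GM] C. Guilbault, M. Moran, *Proper homotopy types and $\mathcal Z$-boundaries of spaces admitting geometric group actions*, arXiv:1707.07760.

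[Ha] P. Haïssinsky, *Hyperbolic groups with planar boundaries*, Invent. Math. 201 (2015).

[HHS] M. Haulmark, G. C. Hruska, B. Sathaye, *Nonhyperbolic Coxeter groups with Menger curve boundary (with erratum)*, arXiv:1812.04649.

[HST] G. C. Hruska, E. Stark, H. C. Tran, *Surface group amalgams that (don't) act on 3-manifolds*, arXiv:1705.01361.

[Hu] J. Humphreys, *Reflection Groups and Coxeter Groups*, Cambridge Univ. Press, 1990.

[Iv] B. Iversen, *Cohomology of Sheaves*, Springer, 1986.

[KK] M. Kapovich, B. Kleiner, *Hyperbolic groups with low-dimensional boundary*, Ann. Sci. École Norm. Sup. 33 (2000).

[MT1] M. Mihalik, S. Tschantz, *Visual decompositions of Coxeter groups*, Groups Geom. Dyn. 3 (2009).

[MT2] M. Mihalik, S. Tschantz, *Geodesically tracking quasi-geodesic paths for Coxeter groups*, Bull. London Math. Soc. 45 (2013).

[Mi] W. J. R. Mitchell, *Defining the boundary of a homology manifold*, Proc. Amer. Math. Soc. 110 (1990).

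[SS] K. Schreve, E. Stark, *Nonplanar graphs in boundaries of CAT(0) groups*, arXiv:1807.02439.

[Swe] E. Swenson, *A cut point theorem for CAT(0) groups*, J. Differential Geom. 53 (1999).

[Św] J. Świątkowski, *Hyperbolic Coxeter groups with Sierpiński carpet boundary*, arXiv:1502.02044.

[Tu] W. T. Tutte, *Toward a theory of crossing numbers*, J. Combin. Theory 8 (1970).
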